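\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\HH}{H}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ade}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
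\newcommand{\G}{\mathcal{G}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}

\begin{document}
\title{Coxeter tori and the cuspidal cohomology of $\GL_{38}(\ZZ)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct cusp forms of level one and weight zero on general linear groups
from characters of cyclotomic class groups. We deduce that $\GL_{38}(\ZZ)$ has
cuspidal cohomology, where the smallest rank previously known was $79$, and we
obtain such forms over every totally real or CM field.
\end{abstract}

\maketitle

\section{Introduction}\label{section:intro}

Let $F$ be a number field and let $n>1$. A cuspidal automorphic representation
of $\GL_n(\Ade_F)$ has \emph{level one} if it is unramified at every finite place,
and \emph{weight zero} if its infinitesimal character is that of the trivial
representation. For $F=\QQ$, such a representation exists exactly when the
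cuspidal cohomology $\HH^*_{\mathrm{cusp}}(\GL_n(\ZZ),\CC)$ is nonzero
\cite[Rem. 1.2]{BCG}.

For a long time only vanishing theorems were available over $\QQ$. Fermigier
\cite{Fer} ruled out $n\le 23$, and Miller \cite{Mil} ruled out $n\le 26$.
Boxer, Calegari and Gee \cite{BCG} found the first examples, with $n=79$, $105$
and $106$, by changing the weight of a symmetric power of a modular form.
They asked for the smallest $n$ that occurs \cite[Problem C]{BCG}. Their theorem
places it between $27$ and $79$, and they point to the computations of Chenevier
and Ta\"ibi \cite{CT} as evidence that it lies near the bottom of this range.

Characters of elliptic tori are the most accessible source of cuspidal
representations. Over a $p$-adic field, Adrian and Roe \cite{AR} describe how such
a character is related to its Langlands parameter. The parameter takes values in
one of Gross' groups of type L, an extension of a Galois group by the dual torus
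which need not split. The resulting correction, the rectifier, is read off from
the Tits lift of a Weyl group element. Over $\QQ$ this source appears useless in
level one, since every nontrivial extension of $\QQ$ ramifies. We will see that it
becomes available modulo $p$ for the norm one torus of $\QQ(\zeta_p)$. This is a
Coxeter torus in an odd orthogonal group, and in characteristic $p$ the sign
carried by the Tits lift is absorbed by a half-integral Tate twist.

The prime $p=23$ illustrates both the construction and its main difficulty. The
class group of $\QQ(\zeta_{23})$ has order $3$, and a nontrivial character $\xi$ of it
induces to a Galois representation of dimension $22$. Modulo $23$ we have
$$\Ind \xi\;\cong\;\bigoplus_{j=0}^{10}\bar\rho\otimes\omega^j,$$
where $\bar\rho$ belongs to the cusp form of weight $12$ and $\omega$ is the cyclotomic
character. The right side is the reduction of the parameter of a Hecke eigenform
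on the even lattices of rank $23$ and determinant $2$. So $\xi$ is realized in level one
and weight zero. The parameter is not cuspidal, however, and this reflects the fact
that $\xi$ is fixed by a subgroup of order $11$ of the Galois group.

Our main result, Theorem \ref{thm:main}, says that a cuspidal parameter does appear
when $\Gal(\QQ(\zeta_p)/\QQ)$ acts faithfully on the group of ideal classes of the form
$\mathfrak a/\bar{\mathfrak a}$. Its dimension may be taken to be any
$n\in\{p-1,p+1\}$ with $n\equiv 0,6 \pmod 8$. Applying this to the irregular prime
$37$, we find in Corollary \ref{cor:38} that
$$\HH^*_{\mathrm{cusp}}(\GL_{38}(\ZZ),\CC)\neq 0 .$$
Thus the smallest rank satisfies $27\le n\le 38$. We do not determine it exactly,
and our method stops at $38$. The construction is insensitive to the base field.
In Theorem \ref{thm:fields} we show that every totally real or CM field carries
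cusp forms of level one and weight zero in arbitrarily large rank, and in rank $40$
if $41$ is unramified in it.

The passage from the torus to the orthogonal group is a fixed point argument for an
isometry of order $p$. The idea is due to Ash \cite{Ash92,Ash03}, who used it to
realize representations induced from $\QQ(\zeta_p)$ in the mod $p$ cohomology of
general linear groups. Treumann and Venkatesh \cite{TV} developed it into a general
form of mod $p$ functoriality. We apply it to the definite groups studied by
Chenevier and Lannes \cite{CL}, where eigenvalues lift to characteristic zero.
For $p=37$ the class group has no nontrivial character with values in a field of
characteristic $p$, so we allow characters with values in a ring with nilpotents.
We then detect irreducibility with a cyclic product of idempotents, a device
suggested by the reducibility ideals of Bella\"iche and Chenevier \cite[Ch. 1]{BC}.
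From \cite{AR} we take the description of toral parameters in Remark \ref{rem:tits}, and our notion of
admissibility resembles theirs, but we prove the global statements that we need directly.

In contrast with \cite{BCG}, we use Arthur's classification \cite{Art}, through the
work of Ta\"ibi \cite{Tai19}. The results that Arthur assumed are the subject of
\cite{AGIKMS} and \cite{HD}.

The paper is arranged as follows. In \S\ref{section:orthogonal} we recall the
parameters and Galois representations attached to eigenforms on a genus of lattices.
In \S\ref{section:class} we find primes for which the Galois action on the class group is
faithful. In \S\ref{section:typeL} we study the parameters of admissible characters, and
in \S\ref{section:neighbours} we relate them to Kneser's neighbour operators. In
\S\ref{section:fields} we produce large irreducible Galois representations and treat
totally real and CM fields. The main theorem is proved in \S\ref{section:38}.

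\section{Notation and Preliminaries}\label{section:notation}

We fix a prime $p\ge5$ and a primitive $p$th root of unity $\zeta$. Put $E=\QQ(\zeta)$ and
$\Gamma=\Gal(E/\QQ)$, and let $c\in\Gamma$ be complex conjugation. For a prime $q$ dividing
$p-1$, let $\Gamma_q$ be the subgroup of $\Gamma$ of order $q$.

For a number field $K$, write $\OO_K$, $\Cl(K)$, $h(K)$ and $G_K$ for its ring of integers,
class group, class number and absolute Galois group. If $v$ is a finite place, then $q_v$
is the order of its residue field and $\Fr_v$ is an arithmetic Frobenius. The $p$-adic
cyclotomic character is $\varepsilon$ and its reduction is $\omega$, so that
$\varepsilon(\Fr_v)=q_v$.

We fix an isomorphism $\CC\cong\bar\QQ_p$. Let $\OO$ be the ring of integers of a finite
extension of $\QQ_p$, which we enlarge when necessary, and let $\kappa$ be its residue field.
The semisimplified reduction of a $p$-adic representation $r$ is written $\bar r$.

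We will estimate groups of invariant ideal classes with Chevalley's formula.

\begin{theorem}[{\cite[Ch. 13, Lem. 4.1]{Lang}}]\label{thm:chevalley}
Let $K'/K$ be a cyclic extension of number fields, with ramification indices $e_v$ at the
finite and infinite places of $K$. Then
$$\#\Cl(K')^{\Gal(K'/K)}=
\frac{h(K)\prod_v e_v}{[K':K]\,[\OO_K^\times:\OO_K^\times\cap\Nm (K'^\times)]}.$$
\end{theorem}

\section{Parameters for definite orthogonal groups}\label{section:orthogonal}

Let $n$ be even, let $L$ be a positive definite even lattice of rank $n+1$ and determinant
$2$, and let $F$ be a totally real field. The group $\SO(L)$ is reductive over $\ZZ$, split
at every prime and compact at infinity \cite[App. B]{CL}. Its dual group is $\Sp_n$.
Let $X$ be the finite set of isometry classes in the genus of $L\otimes\OO_F$. Since the
rank is odd,
$$X=\SO(L)(F)\backslash\SO(L)(\Ade_{F,f})/\SO(L)(\hat\OO_F).$$
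The space $\CC^X$ has a basis of simultaneous eigenvectors for the spherical Hecke algebras.
We fix such a basis and call its members \emph{eigenforms}.

Let $v\nmid2$ be a finite place. A \emph{$v$-neighbour} of a lattice $\Lambda$ in the genus is
a lattice $\Lambda'\subset\Lambda\otimes F$, unimodular at $v$, with
$\Lambda/(\Lambda\cap\Lambda')\cong\Lambda'/(\Lambda\cap\Lambda')\cong\OO_F/v$. It belongs to
the same genus. Sending $\Lambda'$ to the image of $v\Lambda'$ gives a bijection from the
$v$-neighbours of $\Lambda$ to the isotropic lines in $\Lambda/v\Lambda$. Kneser's operator
$$(T_vf)(\Lambda)=\sum_{\Lambda'}f(\Lambda')$$
is the Hecke operator whose Satake transform is $q_v^{(n-1)/2}$ times the character of the
standard representation of $\Sp_n$ (see \cite[Ch. 3 and 6]{CL} and \cite{Voi}).

\begin{theorem}[Arthur, Ta\"ibi]\label{thm:arthur}
Let $f$ be an eigenform. There are self-dual cuspidal representations $\pi_i$ of
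$\GL_{n_i}(\Ade_F)$ of level one and integers $d_i\ge1$ with the following properties.
\begin{enumerate}
\item Each $n_id_i$ is even, and $\sum_i n_id_i=n$.
\item At a finite place $v$, the eigenvalues of the Satake parameter of $f$ are the numbers
$\alpha\, q_v^{j-(d_i-1)/2}$, where $\alpha$ runs over the Satake eigenvalues of $\pi_{i,v}$
and $0\le j<d_i$.
\item At each real place, the numbers $a+j-(d_i-1)/2$, where $a$ runs over the infinitesimal
character of $\pi_i$ and $0\le j<d_i$, are $\pm\frac12,\pm\frac32,\dots,\pm\frac{n-1}2$.
\end{enumerate}
\end{theorem}

This is part of the multiplicity formula \cite[Thm. 4.0.1]{Tai19}, combined with the
description of the unramified members of Arthur packets in \cite[Lem. 4.1.1]{Tai17}.
For $F=\QQ$ see also \cite[Ch. 8]{CL}. We call $\boxplus_i\,\pi_i[d_i]$ the \emph{parameter}
of $f$. If some $n_i$ equals $n$, then $\pi_i$ has level one and weight zero.

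\begin{corollary}\label{cor:galois}
There are continuous semisimple representations $r_i:G_F\to\GL_{n_i}(\bar\QQ_p)$,
unramified outside $p$, such that $r_i(\Fr_v)$ has eigenvalues $\alpha\,q_v^{(n-d_i)/2}$. If
$$r_f=\bigoplus_i\bigoplus_{j=0}^{d_i-1}r_i\otimes\varepsilon^j,$$
then $T_vf=\tr r_f(\Fr_v)\,f$ for all $v\nmid2p$.
\end{corollary}

\begin{proof}
By (3), the infinitesimal character of $\pi_i\otimes|\det|^{(d_i-n)/2}$ consists of distinct
integers at each real place. This representation is cuspidal and essentially self-dual, so
$r_i$ exists by \cite[Thm. 2.1.1]{BLGGT}. The formula for $T_v$ follows from (2).
\end{proof}

\section{Class groups of cyclotomic fields}\label{section:class}

Let $T$ be the torus over $\QQ$ of elements of $E$ with $x\bar x=1$. It is a quotient of the
multiplicative group of $E$ under $x\mapsto x/\bar x$. We use the corresponding map on ideal
classes, and set
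$$C=\{\,[\mathfrak a/\bar{\mathfrak a}]\,\}=\Cl(E)^{1-c}\subset\Cl(E).$$
Note that $c$ acts on $C$ by inversion.

\begin{definition}
The prime $p$ is \emph{faithful} if $\Gamma$ acts faithfully on $C$.
\end{definition}

\begin{lemma}\label{lem:invariants}
If $q$ is an odd prime dividing $p-1$, then $\#\Cl(E)^{\Gamma_q}$ divides $h(E^{\Gamma_q})$.
Moreover $\#C\ge2^{-(p-1)/2}h^-(E)$, where $h^-(E)$ is the relative class number.
\end{lemma}

\begin{proof}
Exactly one place ramifies in $E/E^{\Gamma_q}$, so Theorem \ref{thm:chevalley} gives the first
claim. In $E/E^{\Gamma_2}$ the ramified places are one finite place and $(p-1)/2$ real places.
Hence the kernel of $1-c$ on $\Cl(E)$ has order at most $2^{(p-1)/2}h(E^{\Gamma_2})$.
\end{proof}

\begin{proposition}\label{prop:small}
The primes $37$, $41$ and $47$ are faithful.
\end{proposition}

\begin{proof}
The class numbers are $37$, $11^2$ and $5\cdot139$, and in each case the real subfield has
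class number one \cite[Tables]{Was}. So $C=\Cl(E)$ and $\Gamma_2$ acts nontrivially.

The only Bernoulli number among $B_2,\dots,B_{34}$ that is divisible by $37$ is $B_{32}$. By
Herbrand's theorem \cite[Thm. 6.17]{Was}, $\Gamma$ acts on $C$ through $\omega^{5}$ when $p=37$.
This character has order $36$.

For $p=41$ we must consider $\Gamma_5$. Its fixed points in $C$ form the $11$-part of the
minus class group of the octic subfield. The residues between $1$ and $40$ in the cosets
$6^i\Gamma_5$, for $i=0,1,2,3$, have sums $82,82,123,123$. For a character $\chi$ of order $8$
with $\chi(6)=u$, we get $B_{1,\chi}=(1+u)(u^2-1)$, which has norm $8$. The relative class number
of the octic subfield is therefore $2\prod_\chi(-B_{1,\chi}/2)=1$, and $\Gamma_5$ acts
nontrivially.

For $p=47$, Lemma \ref{lem:invariants} shows that $\Gamma_{23}$ fixes at most
$h(\QQ(\sqrt{-47}))=5$ classes.
\end{proof}

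\begin{proposition}\label{prop:large}
Every sufficiently large prime $p\equiv7\pmod8$ is faithful.
\end{proposition}

\begin{proof}
For $p>7$ the class number of $\QQ(\sqrt{-p})$ is odd. It exceeds $1$, because $2$ splits and
is not the norm of an integer of this field. The norm from $\Cl(E)$ to $\Cl(\QQ(\sqrt{-p}))$ is
surjective, and it remains so on $C$. Thus $\Gamma_2$ acts nontrivially on $C$.

Now let $q$ be odd. The field $E^{\Gamma_q}$ has degree $d\le p/3$ and absolute discriminant
$D=p^{d-1}$. By Minkowski's bound each of its ideal classes contains an integral ideal of norm
at most $\sqrt D$, so
$$h(E^{\Gamma_q})\le\sum_{\mathfrak a}\left(\frac{\sqrt D}{\Nm\mathfrak a}\right)^{5/4}
\le D^{5/8}\,\zeta_{\QQ}(5/4)^d .$$
Hence $\log h(E^{\Gamma_q})\le\frac5{24}\,p\log p+O(p)$. On the other hand
$\log h^-(E)\sim\frac14\,p\log p$ by \cite[Thm. 4.20]{Was}. For large $p$,
Lemma \ref{lem:invariants} now shows that $C$ is too big to be fixed by $\Gamma_q$.
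\end{proof}

\section{Groups of type L in characteristic $p$}\label{section:typeL}

The Artin map followed by $1-c$ is a surjection $G_E\to C$ whose kernel is normal in $G_\QQ$.
Let $\G$ be the quotient of $G_\QQ$ by this kernel. An inertia group at $p$ maps isomorphically
onto $\Gamma$, so $\G=C\rtimes\Gamma$. The field cut out by $\G$ is ramified only at $p$. By
Minkowski's theorem, $G_K$ therefore surjects onto $\G$ whenever $p$ is unramified in $K$.

To a character $\xi:C\to\kappa^\times$ we attach the parameter
$$\varphi_\xi=\Ind_C^{\G}\xi .$$

\begin{remark}\label{rem:tits}
Let $\{b_\tau\}_{\tau\in\Gamma}$ be the standard basis of $\varphi_\xi$. Set
$\langle b_\tau,b_{\tau c}\rangle=\omega(\tau)$, and let all other pairings vanish. This form is
alternating, and $\varphi_\xi$ preserves it with multiplier $\omega$. If $\gamma$ generates
$\Gamma$, then $\omega(\gamma)^{-1/2}\varphi_\xi(\gamma)\in\Sp_{p-1}$ lifts a Coxeter element, so
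it is conjugate to the Tits lift. Its $(p-1)$st power is $\omega(\gamma)^{-(p-1)/2}=-1$. This is
the sign from which the rectifier is computed in \cite{AR}. It prevents the group of type L
inside $\Sp_{p-1}$ from splitting, and the twist by $\omega^{1/2}$ removes it.
\end{remark}

Write $C=C'\times C_p$, where $C_p$ is the Sylow $p$-subgroup. Every $\xi$ is trivial on $C_p$.
To retain information about $C_p$, we impose an admissibility condition, similar to that of \cite{AR}, on the
character $x\mapsto\xi(x)[x]$ with values in the group ring $\kappa[C/C^p]$.

\begin{definition}
The character $\xi$ is \emph{admissible} if its stabilizer $\Gamma_\xi$ in $\Gamma$ acts
faithfully on $C/C^p$.
\end{definition}

For example, the trivial character is admissible when $p=37$.

\begin{lemma}\label{lem:admissible}
If $p$ is faithful, then an admissible character exists.
\end{lemma}

\begin{proof}
Decompose $\Hom(C',\kappa^\times)$ as a product of nontrivial $\Gamma$-stable subgroups, each of
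them an $\ell$-group on which every $\Gamma_q$ with $q\ne\ell$ acts either trivially or without
nontrivial fixed points. Choose a nontrivial element in each factor. If $\ell\mid p-1$ and
$\Gamma_\ell$ acts nontrivially on the factor, choose one that $\Gamma_\ell$ does not fix. Let
$\xi$ be the product of these elements.

If $\Gamma_q$ fixes $\xi$, then it acts trivially on every factor and hence on $C'$. It must then
act nontrivially on $C_p$. Since $q\neq p$, it acts nontrivially on $C/C^p$.
\end{proof}

Let $e_\xi\in\kappa[C']$ be the idempotent attached to $\xi$. For a character $\eta$ of
$\Gamma_\xi$, put
$$U_\eta=\Ind_{C\rtimes\Gamma_\xi}^{\G}(\xi\eta),\qquad
e_\eta=e_\xi\cdot\frac1{\#\Gamma_\xi}\sum_{\gamma\in\Gamma_\xi}\eta(\gamma)^{-1}\gamma\in\kappa[\G].$$
Each $e_\eta$ is an idempotent.

\begin{lemma}\label{lem:constituents}
The $U_\eta$ are simple and pairwise nonisomorphic, and $\varphi_\xi=\bigoplus_\eta U_\eta$. The
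idempotent $e_\eta$ annihilates every simple $\kappa[\G]$-module other than $U_\eta$.
\end{lemma}

\begin{proof}
The normal $p$-subgroup $C_p$ acts trivially on simple modules, and $\G/C_p$ has order prime to
$p$. The claims now follow from Clifford theory and Frobenius reciprocity.
\end{proof}

Let $\Theta:\G\to\kappa[C]^\Gamma$ be the trace of the representation induced from the
tautological character $C\to\kappa[C]^\times$. Thus
$$\Theta(g)=\sum_{\tau\in\Gamma}[\tau(g)]\ \mbox{ for $g\in C$},\qquad
\Theta(g)=0\ \mbox{ for $g\notin C$}.$$
We extend $\Theta$ linearly to $\kappa[\G]$. The next proposition shows that $\Theta$ links all of
the $U_\eta$ together.

\begin{proposition}\label{prop:cycle}
Let $\xi$ be admissible. There are $y_1,\dots,y_N\in\kappa[C]$ and a list $\eta_0,\dots,\eta_N$
containing every character of $\Gamma_\xi$ such that
$$z=e_{\eta_N}y_N\,e_{\eta_{N-1}}y_{N-1}\cdots e_{\eta_1}y_1\,e_{\eta_0}$$
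has the following properties:
\begin{enumerate}
\item $\Theta(z)\,e_\xi\ne0$,
\item the image of $z$ in $\kappa[\Gamma]$ is zero.
\end{enumerate}
\end{proposition}

\begin{proof}
If $C_p$ is trivial, then $\Gamma_\xi$ is trivial and $\xi\neq1$. In this case we take $N=0$ and
$z=e_\xi$, for which $\Theta(z)e_\xi=e_\xi$.

Otherwise let $\nn$ be the augmentation ideal of $\kappa[C_p]$, so that
$\nn/\nn^2\cong\kappa\otimes C/C^p$. The order $m$ of $\Gamma_\xi$ divides $p-1$. We may therefore
lift a basis of $\nn/\nn^2$ consisting of eigenvectors to elements $x_1,\dots,x_s\in\nn$ with
$$\gamma x_i\gamma^{-1}=a_i(\gamma)x_i\qquad(\gamma\in\Gamma_\xi).$$
It follows that $x_ie_\eta=e_{\eta a_i}x_i$. By admissibility, the $a_i$ generate the character
group of $\Gamma_\xi$.

Form the directed multigraph whose vertices are the characters of $\Gamma_\xi$, with an edge
$\eta\to\eta a_i$ labelled $x_i$ for each $\eta$ and $i$. It is connected, and every vertex has
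indegree and outdegree $s$. So it has an Euler circuit starting at $\eta_0=1$. Let
$\eta_0,\dots,\eta_N$ be the successive vertices and $y_1,\dots,y_N$ the successive labels. Each
label is used $m$ times, whence
$$z=y\,e_{\eta_0},\qquad y=x_1^m\cdots x_s^m .$$
As $y\in\nn$, we obtain (2). The quotient $\kappa[C/C^p]$ of $\kappa[C_p]$ is
$\kappa[x_1,\dots,x_s]/(x_1^p,\dots,x_s^p)$, and $m<p$, so $y\ne0$. Finally,
$$\Theta(z)\,e_\xi=\frac1m\sum_{\tau\in\Gamma}\tau(y\,e_\xi)\,e_\xi=y\,e_\xi,$$
because $\tau(e_\xi)e_\xi=0$ for $\tau\notin\Gamma_\xi$ and $y$ is fixed by $\Gamma_\xi$. This element
of $\kappa[C_p]\otimes\kappa[C']$ is nonzero.
\end{proof}

\section{The relationship between Kneser neighbours and the Coxeter torus}\label{section:neighbours}

For the rest of the paper we assume that
\begin{equation}\label{eq:n}
n\in\{p-1,\,p+1\}\qquad\mbox{and}\qquad n\equiv0,6\pmod 8 .\tag{$\star$}
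\end{equation}

\begin{lemma}\label{lem:lattice}
There is a positive definite even lattice $L$ of rank $n+1$ and determinant $2$ that contains
the root lattice $A_{p-1}$.
\end{lemma}

\begin{proof}
Suppose that $n=p-1$. Then $p\equiv\pm1\pmod8$, so $i^2\equiv2\pmod p$ for some $0<i<p$. The dual
of $A_{p-1}$ contains a vector $x$ with $x\cdot x=i(p-i)/p$. Let $\ZZ u$ be the lattice with
$u\cdot u=2p$. The vector $x+u/p$ lies in the dual of $A_{p-1}\oplus\ZZ u$, and its norm
$(i(p-i)+2)/p$ is an even integer. Adjoining it gives an even lattice of determinant
$2p^2/p^2=2$.

Suppose that $n=p+1$, and write $D_m^+$ for the usual even unimodular overlattice of $D_m$ when
$8\mid m$. If $8\mid n$, take $L=D_n^+\oplus A_1$. If $8\mid n+2$, take the orthogonal complement
in $D_{n+2}^+$ of a root of $D_{n+2}$. In both cases $L\supset D_n\supset A_{p-1}$.
\end{proof}

Fix such an $L$. A Coxeter element of $A_{p-1}$ is a product of reflections in roots, so it acts
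on $L$, with order $p$. Its centralizer in $\SO(L\otimes\QQ)$ is $T$ if $n=p-1$, and is the product
of $T$ with a form of $\SO_3$ if $n=p+1$.

Let $F$ be a totally real field in which $p$ is unramified, and let $X$ be as in
\S\ref{section:orthogonal}. Then $\Gal(F(\zeta)/F)=\Gamma$, and $\OO_F\otimes\ZZ[\zeta]$ is the ring of
integers of $F(\zeta)$. Write $Y\subset X$ for the set of classes of lattices with an isometry of
order $p$.

Let $\sigma$ be such an isometry of $\Lambda$, and put
$\Lambda_0=\ker(1+\sigma+\dots+\sigma^{p-1})$. Since $n+1<2(p-1)$, this is a projective module of rank
one over $\OO_{F(\zeta)}$, with $\zeta$ acting as $\sigma$. Let $[\Lambda,\sigma]\in\Cl(E)$ be the norm of
its class, and define
$$s(\Lambda)=\sum_{\tau\in\Gamma}\tau[\Lambda,\sigma]\in\kappa[\Cl(E)].$$

\begin{lemma}\label{lem:s}
The element $s(\Lambda)$ depends only on the class of $\Lambda$ in $Y$, and $s(L\otimes\OO_F)=-1$.
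\end{lemma}

\begin{proof}
As $p$ is unramified in $F$, a faithful representation over $F$ of a group of order $p^2$ has
dimension at least $2(p-1)$. So $\langle\sigma\rangle$ is a Sylow subgroup of the finite group of
isometries of $\Lambda$, and any other isometry of order $p$ is conjugate to a power of $\sigma$.
Conjugating $\sigma$ does not change $[\Lambda,\sigma]$, while replacing $\sigma$ by a power moves this
class by an element of $\Gamma$. This gives the first claim.

For the Coxeter element acting on $L$, the lattice $L_0$ is integral and contains $A_{p-1}$ with
finite index. The latter has determinant $p$, so $L_0=A_{p-1}\cong(1-\zeta)\ZZ[\zeta]$. This module is
free, and $s(L\otimes\OO_F)=p-1$.
\end{proof}

Let $\TT\subset\End(\OO^X)$ be the $\OO$-algebra generated by the $T_v$ with $v\nmid2p$. Define a
representation $\delta$ of $\Gamma$ by
$$\delta=0\ \mbox{ if $n=p-1$},\qquad\delta=1\oplus\omega\ \mbox{ if $n=p+1$}.$$

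\begin{proposition}\label{prop:smith}
There is a homomorphism of $\OO$-algebras $\beta:\TT\to\kappa[C]$ such that
$$\beta(T_v)=\Theta(\Fr_v)+\tr\delta(\Fr_v)\qquad\mbox{for all $v\nmid2p$}.$$
\end{proposition}

\begin{proof}
Put $A=\kappa[\Cl(E)]$. Let $\Lambda$ have an isometry $\sigma$ of order $p$. The $v$-neighbours that
are not stable under $\sigma$ fall into orbits of $p$ isometric lattices. Hence for $f\in A^X$ we have
$$(T_vf)(\Lambda)=\sum_{\sigma\Lambda'=\Lambda'}f(\Lambda'),$$
and every $\Lambda'$ in this sum lies in $Y$. The $A$-linear action of $\TT$ on $A^X$ therefore
descends to the quotient $A^Y$. We compute $T_vs$.

The stable neighbours correspond to the isotropic eigenlines of $\sigma$ in $\Lambda/v\Lambda$. Since
$v\nmid p$, the completion of $\Lambda$ at $v$ is the orthogonal sum of the completions of $\Lambda_0$ and
$\Lambda^\sigma$, both of which are unimodular.

First consider the eigenvalue $1$. The quadratic space $\Lambda^\sigma/v\Lambda^\sigma$ is nondegenerate, of
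dimension $1$ or $3$. It has $0$ or $1+q_v$ isotropic lines, and in either case this number is
$\tr\delta(\Fr_v)$ in $\kappa$. The corresponding neighbours alter only the summand $\Lambda^\sigma$ at
$v$. They satisfy $\Lambda'_0=\Lambda_0$, so $s(\Lambda')=s(\Lambda)$.

Other eigenvalues occur only if $q_v\equiv1\pmod p$, that is, only if the image of $\Fr_v$ in $\G$
lies in $C$. In that case $v$ splits completely in $F(\zeta)$, and there is one eigenline for each prime
$w\mid v$. It is isotropic, since its eigenvalue does not square to $1$. The corresponding neighbour
has $\Lambda'_0=\bar ww^{-1}\Lambda_0$ and the same summand $\Lambda^\sigma$ at $v$. Indeed, this lattice
is unimodular at $v$ because the adjoint of $\sigma$ is $\sigma^{-1}$, and $v\Lambda'$ maps onto the
$w$-component of $\Lambda_0/v\Lambda_0$. By class field theory, the classes
$\Nm_{F(\zeta)/E}(\bar ww^{-1})$ for $w\mid v$ are the $\Gamma$-translates of the image of $\Fr_v$ in $C$.
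Their sum in $A$ is the $\Gamma$-invariant element $\Theta(\Fr_v)$. So these neighbours contribute
$\Theta(\Fr_v)s(\Lambda)$.

We have shown that $T_vs=(\Theta(\Fr_v)+\tr\delta(\Fr_v))\,s$ in $A^Y$. By Lemma \ref{lem:s} one of
the values of $s$ is a unit, so the eigenvalues of $s$ define a homomorphism on $\TT$.
\end{proof}

\begin{remark}\label{rem:rectifier}
Let $n=p+1$. The function $s$ is constant along the factor $\SO_3$ of the centralizer, so one might
expect that factor to contribute the term $1[2]$ to a parameter. By Corollary \ref{cor:galois}, such a
term reduces to $\omega^{(p-1)/2}\otimes\delta$. The true contribution is $\delta$. The quadratic character
$\omega^{(p-1)/2}$ of Remark \ref{rem:tits} thus plays the part of a rectifier, and in
\S\ref{section:38} we will use the fact that it is nontrivial.
\end{remark}

\section{Cusp forms over totally real and CM fields}\label{section:fields}

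We keep the notation of \S\ref{section:neighbours}.

\begin{proposition}\label{prop:irreducible}
Let $\xi$ be admissible, and let $K/F$ be a finite extension in which $p$ is unramified. There is an
eigenform $f$ such that
\begin{enumerate}
\item $\bar r_f\cong\varphi_\xi\oplus\delta$,
\item $r_f|_{G_K}$ has an irreducible constituent $W$ for which $\bar W$ contains $\varphi_\xi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\OO$ large enough that all the $r_f$, and all irreducible constituents of their restrictions
to $G_K$, are defined over it. The eigenvalues embed $\TT$ as a closed subalgebra of $\prod_f\OO$. By
Corollary \ref{cor:galois} and the Chebotarev density theorem, the continuous function
$t=(\tr r_f)_f$ on $G_F$ takes values in $\TT$. Proposition \ref{prop:smith} then gives
$$\beta\circ t=\Theta+\tr\delta$$
on $G_F$, and so on $\OO[G_F]$.

The ring $\kappa[C]e_\xi$ is local, with residue map $\xi$. Let $\mm$ be the kernel of $\xi\circ\beta$.
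The homomorphism $\beta_\xi=e_\xi\beta$ factors continuously through the local factor $\TT_\mm$ of
$\TT$. This factor is a closed subalgebra of $\prod_{f\in B}\OO$, where $B$ is the set of eigenforms
whose eigenvalues reduce to $\xi\circ\beta$.

Let $f\in B$. Then $\bar r_f$ and $\varphi_\xi\oplus\delta$ have the same trace. The traces of absolutely
simple modules are linearly independent, so the multiplicities in these two representations are
congruent modulo $p$. Those in $\varphi_\xi\oplus\delta$ are at most $2$, so it is contained in
$\bar r_f$. Both have dimension $n$, and (1) follows.

Suppose that (2) fails for every $f\in B$. Take $z$ as in Proposition \ref{prop:cycle}. Since $G_K$
surjects onto $\G$, we may lift the $e_\eta$ and $y_i$ to elements $\tilde e_\eta$ and $\tilde y_i$ of
$\OO[G_K]$. For $a\ge1$, put
$$z_a=\tilde e_{\eta_N}^{\,a}\,\tilde y_N\cdots\tilde e_{\eta_1}^{\,a}\,\tilde y_1\,\tilde e_{\eta_0}^{\,a}.$$
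Each $z_a$ lifts $z$, so $\beta_\xi(t(z_a))=\Theta(z)e_\xi$ is nonzero and independent of $a$.

Now let $W$ be an irreducible constituent of $r_f|_{G_K}$ with $f\in B$. By (1), $\bar W$ is a
$\kappa[\G]$-module, and by assumption it omits some $U_\eta$. Lemma \ref{lem:constituents} shows that
$\tilde e_\eta$ acts nilpotently on the reduction of a stable lattice in $W$. Thus $\tilde e_\eta^{\,a}$
tends to zero on $W$. As $\eta$ occurs among $\eta_0,\dots,\eta_N$, so does $z_a$. It follows that
$t(z_a)$ tends to zero in $\TT_\mm$, which contradicts the continuity of $\beta_\xi$.
\end{proof}

\begin{theorem}\label{thm:fields}
Let $K$ be a totally real or CM field. If $p\equiv\pm1\pmod8$ is faithful and unramified in $K$, then
$\GL_{p-1}(\Ade_K)$ has a self-dual cuspidal representation of level one and weight zero. In
particular, such representations exist over $K$ in infinitely many ranks, and they exist in rank $40$
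if $41$ is unramified in $K$.
\end{theorem}

\begin{proof}
Let $F$ be the maximal totally real subfield of $K$, and take $n=p-1$. By Lemma \ref{lem:admissible}
and Proposition \ref{prop:irreducible}, some $r_f|_{G_K}$ is irreducible. The parameter of $f$ is then a
single cuspidal representation $\pi$ of $\GL_n(\Ade_F)$, which has level one and weight zero. This
settles the case $K=F$.

If $K\ne F$, let $\chi$ be the quadratic character of $K/F$. An isomorphism $\pi\cong\pi\otimes\chi$ would
give $r_f\cong r_f\otimes\chi$ and make $r_f|_{G_K}$ reducible. So the base change of $\pi$ to $K$ is
cuspidal, and it is compatible with local base change at every place
\cite[Ch. 3, Thm. 4.2 and 5.1]{AC}. It therefore has level one and weight zero. The last assertion
follows from Propositions \ref{prop:large} and \ref{prop:small}.
\end{proof}

\section{Cuspidal cohomology of $\GL_{38}(\ZZ)$}\label{section:38}

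We now take $F=\QQ$. When $n=p+1$, Proposition \ref{prop:irreducible} leaves two dimensions
unaccounted for. The following lemma shows that they cannot come from a modular form.

\begin{lemma}\label{lem:modular}
Let $g=\sum a_m q^m$ be a normalized cuspidal eigenform for $\SL_2(\ZZ)$ of weight $k\le p+1$, with
coefficients in $\OO$, and put $j=(p+1-k)/2$. Then $\ell^ja_\ell\ne1+\ell$ in $\kappa$ for some prime
$\ell\ne p$.
\end{lemma}

\begin{proof}
We use the operator $\theta=q\,d/dq$ and the filtration $w$ on modular forms modulo $p$
\cite[\S3]{SD}. The filtration of a nonzero form $h$ is congruent to its weight modulo $p-1$ and is
never $2$. Also $w(\theta h)\le w(h)+p+1$, with equality if $p\nmid w(h)$. The Eisenstein series of weight
$p+1$ reduces to
$$P=-\tfrac1{24}+\sum_{m\ge1}\sigma_1(m)q^m .$$
Hence $w(P)=p+1$, and $w(\theta^iP)=(i+1)(p+1)$ for $0\le i\le p-1$.

Suppose that $\ell^ja_\ell=1+\ell$ in $\kappa$ for all $\ell\ne p$. Since $\ell^{2j+k-1}=\ell$ in $\kappa$, the
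Hecke relations give $m^ja_m=\sigma_1(m)$ for all $m$ prime to $p$. In other words,
$$\theta^{j+1}g=\theta P .$$
If $j\ge1$, we apply $\theta^{p-1-j}$ and use $\theta^p=\theta$ to get $\theta g=\theta^{p-j}P$. The left side has
filtration at most $2p$. The right side has filtration $(p-j+1)(p+1)$, which is larger because
$j\le(p-1)/2$. If $j=0$, then $g-P$ is a form of weight $p+1$ with nonzero constant term. Its filtration
is $p+1$, so $\theta(g-P)\neq0$. Both cases are impossible.
\end{proof}

\begin{theorem}\label{thm:main}
Let $p$ be faithful and let $n$ satisfy \eqref{eq:n}. Then $\GL_n(\Ade_\QQ)$ has a self-dual cuspidal
representation of level one and weight zero.
\end{theorem}

\begin{proof}
Theorem \ref{thm:fields} covers $n=p-1$, so let $n=p+1$. Choose an admissible $\xi$ by
Lemma \ref{lem:admissible}, and take $f$ and $W$ as in Proposition \ref{prop:irreducible} with $K=\QQ$.
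Since $\dim W\ge p-1>n/2$, we may number the terms of the parameter of $f$ so that $W$ is a constituent
of $r_1$ and $d_1=1$. The integer $n_1$ is even by Theorem \ref{thm:arthur}. It is therefore $p-1$ or
$p+1$, and we must exclude the first possibility.

Suppose that $n_1=p-1$. Then $\bar r_1=\bar W=\varphi_\xi$. The parameter has exactly one other term
$\pi_2[d_2]$, with $n_2d_2=2$, and the corresponding summand of $r_f$ reduces to $\delta=1\oplus\omega$.

If $n_2=1$, then $\pi_2$ is a self-dual Hecke character of $\QQ$ of level one, so it is trivial. The
summand is $\varepsilon^{(p-1)/2}\oplus\varepsilon^{(p+1)/2}$. As $p\ge5$, its reduction does not contain the
trivial character, a contradiction.

If $n_2=2$, then by Theorem \ref{thm:arthur}(3) the representation $\pi_2$ is generated by a holomorphic
cuspidal eigenform $g$ for $\SL_2(\ZZ)$ of even weight $k\le p+1$. For $\ell\ne p$ the trace of
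$r_2(\Fr_\ell)$ is $\ell^{(p+1-k)/2}a_\ell$, and this must reduce to $1+\ell$. This contradicts
Lemma \ref{lem:modular}.

Thus $n_1=n$, and $\pi_1$ is the required representation.
\end{proof}

\begin{corollary}\label{cor:38}
We have $\HH^*_{\mathrm{cusp}}(\GL_n(\ZZ),\CC)\ne0$ for $n=38$, $40$, $46$ and $48$. The smallest $n>1$ for
which $\GL_n(\ZZ)$ has cuspidal cohomology satisfies $27\le n\le38$.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:small}, Theorem \ref{thm:main} applies to the pairs $(p,n)=(37,38)$, $(41,40)$,
$(47,46)$ and $(47,48)$. The resulting representations contribute to cuspidal cohomology by
\cite[Rem. 1.2]{BCG}. The lower bound is \cite[Thm. 1.6]{Mil}.
\end{proof}

We close by explaining why the construction cannot go below $38$. The field $\QQ(\zeta_p)$ has class
number one for $p\le19$. Its class number is $3$, $8$ and $9$ for $p=23$, $29$ and $31$, and abelian groups
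of these orders have no automorphisms of order $22$, $28$ and $30$ respectively. So $37$ is the first
faithful prime. Rank $36$ is excluded by \eqref{eq:n}, since there is no positive definite even lattice
of rank $37$ and determinant $2$. The ranks $27\le n\le37$ therefore remain undecided.

\end{document}
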